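\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conditionF}{Condition (F)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\shB}{\mathcal{B}}
\newcommand{\shC}{\mathcal{C}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Se}{\mathsf{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ku}{Ku}
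\DeclareMathOperator{\gdim}{gdim}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Br}{Br}
\newcommand{\Knum}{K_{\mathrm{num}}}

\title{On Geometric Dimensions of Kuznetsov Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the derived category of a smooth projective $n$-fold has a connected Calabi--Yau component of dimension $n-1$, then the $n$-fold is birational to a conic bundle and the component contains a line bundle on the general conic. We deduce that the Kuznetsov component of a cubic or Gushel--Mukai fourfold embeds into the derived category of a threefold if and only if it is the derived category of a K3 surface twisted by a Brauer class of order at most two. This determines its geometric dimension in all cases, and the value is four for a very general fourfold. The proof uses partial connections along the foliation defined by an $(n-1)$-form, together with one mutation.
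\end{abstract}

\maketitle

\section{Introduction}

Kuznetsov components of Fano varieties behave like noncommutative varieties of smaller dimension, and one would like to know how small an ordinary variety can contain them. Kuznetsov \cite[Definition 3.5]{Kuz16} defined the \emph{geometric dimension} $\gdim\shA$ of a category $\shA$ as the least dimension of a smooth projective variety $Y$ such that $\shA$ is an admissible subcategory of $D(Y)$. This invariant is related to rationality, since blowing up an $N$-fold only creates components of geometric dimension at most $N-2$.

The main test case is the K3 category $\Ku(W)$ of a cubic or Gushel--Mukai fourfold $W$, for which Hochschild homology gives $2\leq\gdim\Ku(W)\leq4$. The value $2$ is expected to occur only for derived categories of K3 surfaces \cite[\S3]{KP}, and the question of embedding a Kuznetsov component into a threefold appears in the problem list \cite[\S3]{Problems}. Rational Hodge structures do not exclude threefolds. Indeed, by \cite{BD} and the Lefschetz theorem, the primitive cohomology of a cubic fourfold occurs in $H^2$ of a smooth ample divisor in its variety of lines.

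We first study semiorthogonal decompositions (SOD) of a variety of arbitrary dimension. Call an admissible subcategory $\shA$ \emph{anisotropic in degree $m$} if $\HH_m(\shA)\neq0$ and the Mukai pairing satisfies $\langle a,\bar a\rangle\neq0$ for all nonzero $a\in\HH_m(\shA)$. This does not depend on the embedding of $\shA$, and it holds for every connected Calabi--Yau category of dimension $m$ (Example \ref{examples}).

\begin{theorem}\label{main}
Let $Y$ be a smooth projective variety of dimension $n\geq2$ with an SOD $D(Y)=\langle\shA,\shB\rangle$ in which $\shA$ is anisotropic in degree $n-1$. Then there are a dense open subset $Y_U\subset Y$, a smooth projective morphism $f\colon Y_U\to U$ with fibers $\PP^1$, and an integer $k$, such that for every fiber $C$ of $f$:
\begin{enumerate}
\item $\shO_C(k)\in\shA$ and $\shO_C(k+1)\in\shB$;
\item the derived restriction to $C$ of any object of $\shA$ lies in $\langle\shO_C(k)\rangle\subset D(C)$;
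\item the Serre functor of $\shA$ satisfies $\Se_{\shA}(\shO_C(k))\cong\shO_C(k)[n-1]$.
\end{enumerate}
\end{theorem}

We then apply this result to K3 categories. Write $\Knum$ for the numerical Grothendieck group and $\chi$ for the Euler form.

\begin{theorem}\label{K3}
Let $W$ be a smooth cubic fourfold or a smooth Gushel--Mukai fourfold. The following are equivalent:
\begin{enumerate}
\item[(a)] $\Ku(W)$ embeds into $D(Y)$ for a smooth projective threefold $Y$;
\item[(b)] there are $v,w\in\Knum(\Ku(W))$ with $\chi(v,v)=0$ and $\chi(w,v)=2$;
\item[(c)] $\Ku(W)\cong D(M,\alpha)$ for a K3 surface $M$ and a class $\alpha\in\Br(M)$ with $\alpha^2=1$.
\end{enumerate}
The geometric dimension of $\Ku(W)$ is given by Table \ref{table}. In particular, if $W$ is very general, then $\Ku(W)$ embeds into the derived category of no smooth projective threefold.
\end{theorem}

\begin{table}[ht]
\centering
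\begin{tabular}{|c|c|c|}
\hline
$\Ku(W)$ & $\gdim\Ku(W)$ & example of a cubic\\
\hline
$D(M)$ for a K3 surface $M$ & $2$ & general Pfaffian\\
as in (c), but not as in the first row & $3$ & very general with a plane\\
not as in (c) & $4$ & very general\\
\hline
\end{tabular}
\medskip
\caption{Geometric dimensions of K3 categories}\label{table}
\end{table}

Theorem \ref{main} also applies to categories that are not Calabi--Yau.

\begin{theorem}\label{other}\mbox{}
\begin{enumerate}
\item Let $W\subset\PP^{N+1}$ be a smooth hypersurface of dimension $N\geq3$ and degree $d$, where $(N+2)/2<d\leq N+1$. Then $\gdim\Ku(W)=N$.
\item Let $D(X)\hookrightarrow D(Y)$ be an embedding, where $X$ and $Y$ are smooth projective, $\dim Y=\dim X+1\geq2$ and $H^0(X,\omega_X)\neq0$. Then $Y$ is birational to a conic bundle. If $X$ is of general type, then $Y$ is birational to a conic bundle over $X$.
\end{enumerate}
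\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item The closest earlier result is due to Kawatani and Okawa \cite{KO}. They let a holomorphic $n$-form act on the decomposition triangle of a skyscraper sheaf, and conclude that one component of any SOD is supported on the base locus of $|K_Y|$. See \cite{Lin} for related results on Calabi--Yau components of dimension $n$. We use the same triangle in Hochschild degree $n-1$, where the classes act through extensions and no longer split the skyscraper sheaf.
\item The implication (b)$\Rightarrow$(c) is a standard consequence of the theory of moduli spaces in \cite{BLMNPS} and \cite{PPZ}. The new implication is (a)$\Rightarrow$(b). The first two examples in Table \ref{table} come from \cite{Kuz10}.
\end{enumerate}
\end{remark}

The proof of Theorem \ref{main} has four parts. First, anisotropy produces a class in $\HH_{n-1}(\shA)$ and a class in $\HH_{n-1}(\shB)$ with the same nonzero $(n-1,0)$-component. They define one foliation by curves, and they equip the cohomology sheaves of all objects of $\shA$ and $\shB$ with twisted connections along it. Second, decomposing a skyscraper sheaf $\shO_y$ gives two such sheaves that differ only at $y$. This forces the leaf through $y$ to be an algebraic curve $C$, say of genus $g$. Third, the two components acquire slopes $\mu_{\shA}<\mu_{\shB}$ on a general $C$. Fourth, the same inequality for the mutated SOD $\langle\shB\otimes\omega_Y,\shA\rangle$ reads $\mu_{\shB}+2g-2<\mu_{\shA}$, so that $g=0$.

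The connections are constructed in Section \ref{sec:flat}, and the local computations are made in Section \ref{sec:local}. We prove Theorem \ref{main} in Section \ref{sec:proof} and the other two theorems in Section \ref{sec:app}.

\subsection*{Conventions}
We work over $\CC$, and varieties are connected. We write $D(Y)$ for the bounded derived category of coherent sheaves. In an SOD $\langle\shA,\shB\rangle$ we have $\Hom(\shB,\shA)=0$. Sheaves on a subvariety are identified with their pushforwards. For a Fano hypersurface $W\subset\PP^{N+1}$ of degree $d$, we put $\Ku(W)=\langle\shO_W,\dots,\shO_W(N+1-d)\rangle^{\perp}$. For Gushel--Mukai fourfolds, $\Ku(W)$ is the category defined in \cite{KP}.

An \emph{embedding} is a fully faithful functor of Fourier--Mukai type, or equivalently one that lifts to the natural dg enhancements \cite{Toen}. The same convention applies to equivalences. It is no restriction in Theorem \ref{other}(2), by Orlov's theorem \cite[Theorem 5.14]{Huy}. Nor is it one in Theorem \ref{K3}, because those categories have unique dg enhancements \cite{LPZ}.

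\section{Flat Subcategories}\label{sec:flat}

Until the end of Section \ref{sec:proof}, $Y$ is a smooth projective variety of dimension $n\geq2$.

\subsection{Hochschild Homology of Components}
Put
\[
\HH_m(Y)=\bigoplus_{p-q=m}H^{p,q}(Y)\subset H^*(Y,\CC).
\]
A Fourier--Mukai functor $\Phi$ acts on cohomology through the Mukai vector of its kernel. The resulting map $\Phi^H$ commutes with complex conjugation and preserves the degree $m$. The Mukai pairing is
\[
\langle a,b\rangle=\int_Y e^{c_1(Y)/2}\,a^\vee\, b,\qquad\text{where } a^\vee=\sqrt{-1}^{\,j}a\ \text{ for } a\in H^j(Y,\CC).
\]
It pairs $\HH_m$ perfectly with $\HH_{-m}=\overline{\HH_m}$, and adjoint functors induce adjoint maps. See \cite[\S3]{Cal05} and \cite[\S5.2]{Huy}.

Let $D(Y)=\langle\shA,\shB\rangle$. The projection functors $\pr_{\shA}$ and $\pr_{\shB}$ have kernels that fit into a triangle $P_{\shB}\to\Delta_*\shO_Y\to P_{\shA}$ \cite[Theorem 7.1]{Kuz11}. Hence $\pr_{\shA}^H$ and $\pr_{\shB}^H$ are complementary idempotents. Their images give Kuznetsov's decomposition \cite{Kuz09}
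\[
\HH_m(Y)=\HH_m(\shA)\oplus\HH_m(\shB).
\]
By adjunction, $\langle\HH_\bullet(\shB),\HH_\bullet(\shA)\rangle=0$. Thus the sesquilinear form $\langle a,\bar b\rangle$ is block triangular, and it is nondegenerate on both summands. An embedding $\shA\hookrightarrow D(Y')$ identifies $\HH_\bullet(\shA)$ with the Hochschild homology of its image, compatibly with conjugation and, again by adjunction, with the pairing. So anisotropy is preserved by embeddings.

\begin{example}\label{examples}
The following categories are anisotropic in degree $m$.
\begin{enumerate}
\item Any $\shA$ with $\dim\HH_m(\shA)=1$, by nondegeneracy. This includes connected Calabi--Yau categories of dimension $m$, for which $\HH_m\cong\HH^0=\CC$ \cite[\S5]{Kuz19}.
\item $D(X)$, where $\dim X=m$ and $H^0(X,\omega_X)\neq0$. Here $\HH_m=H^{m,0}(X)$, and $\int_X s\wedge\bar s\neq0$ for $s\neq0$.
\item $\Ku(W)$, where $W$ is a smooth Fano hypersurface, $m\neq0$ and $\HH_m(W)\neq0$. Exceptional objects contribute only to $\HH_0$, so $\HH_m(\Ku(W))=\HH_m(W)$. This is a single Hodge component of the primitive middle cohomology, and the Hodge--Riemann relations apply.
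\end{enumerate}
\end{example}

In degree $n-1$ there are only two Hodge components:
\[
\HH_{n-1}(Y)=H^{n-1,0}(Y)\oplus H^{n,1}(Y).
\]

\begin{lemma}\label{twoclasses}
If $\shA$ is anisotropic in degree $n-1$, then there are classes $a\in\HH_{n-1}(\shA)$ and $b\in\HH_{n-1}(\shB)$ such that $a-b\in H^{n,1}(Y)$ and $a\notin H^{n,1}(Y)$.
\end{lemma}

\begin{proof}
The subspace $K=H^{n,1}(Y)$ has half the dimension of $\HH_{n-1}(Y)$, by Serre duality and Hodge symmetry. It is totally isotropic for the sesquilinear form, because $2(n+1)>2n$. If $K\subset\HH_{n-1}(\shB)$, then nondegeneracy gives $\dim\HH_{n-1}(\shB)\geq2\dim K$. This contradicts $\HH_{n-1}(\shA)\neq0$.

So we can choose an element of $K\setminus\HH_{n-1}(\shB)$ and write it as $a-b$, with $a\in\HH_{n-1}(\shA)$ and $b\in\HH_{n-1}(\shB)$. Then $a\neq0$. Hence $\langle a,\bar a\rangle\neq0$, and therefore $a\notin K$.
\end{proof}

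\subsection{Twisted Partial Connections}
A derivation $\partial\colon\shO_Y\to\omega_Y$ is the same as a form $\sigma\in H^0(Y,\Omega_Y^{n-1})$, through the formula $\partial h=dh\wedge\sigma$. When it is nonzero, it defines a foliation by curves. We need a twisted version of the partial connections of Baum and Bott \cite{BB}.

\begin{definition}
Let $\tau=(\tau_{ij})$ be a \v{C}ech $1$-cocycle with values in $\omega_Y$ for an open cover $(Y_i)$. A \emph{$(\partial,\tau)$-connection} on a coherent sheaf $F$ is a collection of $\CC$-linear maps $\nabla_i\colon F|_{Y_i}\to\omega_Y\otimes F|_{Y_i}$ such that
\begin{equation}\label{connection}
\nabla_i(hx)=h\nabla_ix+\partial h\otimes x,\qquad \nabla_ix-\nabla_jx=\tau_{ij}\otimes x
\end{equation}
for local sections $h$ of $\shO_Y$ and $x$ of $F$. A subcategory $\shC\subset D(Y)$ is \emph{flat along $\partial$} if there is a single cocycle $\tau$ such that every cohomology sheaf of every object of $\shC$ admits a $(\partial,\tau)$-connection.
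\end{definition}

Let $L$ be a line bundle with local generators $\ell_i$, and write $\ell_j=g_{ij}\ell_i$. If $F$ has a $(\partial,\tau)$-connection, then $x\otimes\ell_i\mapsto\nabla_ix\otimes\ell_i$ is a $(\partial,\tau^L)$-connection on $F\otimes L$, where
\begin{equation}\label{twist}
\tau^L_{ij}=\tau_{ij}+g_{ij}^{-1}\partial g_{ij}.
\end{equation}
Thus $\shC\otimes L$ is flat along $\partial$ whenever $\shC$ is.

Connections arise from extensions on $Y\times Y$ of the form
\begin{equation}\label{J}
\eta\colon\qquad0\longrightarrow\Delta_*\omega_Y\longrightarrow J\longrightarrow\Delta_*\shO_Y\longrightarrow0.
\end{equation}
Regard $J$ as a sheaf of $\shO_Y$-bimodules, and choose local lifts $e_i\in J$ of $1$. Set
\[
\partial_\eta h=e_ih-he_i,\qquad\tau_{ij}=e_i-e_j.
\]
Then $\partial_\eta\colon\shO_Y\to\omega_Y$ is a derivation that does not depend on the lifts. It depends linearly on the extension class $\eta$, and it vanishes exactly when \eqref{J} splits locally. Viewed as a sequence of kernels, \eqref{J} gives for every $E\in D(Y)$ a triangle
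\[
\omega_Y\otimes E\longrightarrow J\otimes_{\shO_Y}E\longrightarrow E\xrightarrow{\ \eta_E\ }\omega_Y\otimes E[1].
\]

\begin{lemma}\label{splitting}
If $\eta_E=0$, then every cohomology sheaf of $E$ has a $(\partial_\eta,\tau)$-connection.
\end{lemma}

\begin{proof}
The map $J\otimes E\to E$ has a section. Since $J$ is locally free as a right module, the functor $J\otimes-$ is exact. So for each cohomology sheaf $F$ of $E$, the map $J\otimes F\to F$ has an $\shO_Y$-linear section $s$. On $Y_i$, write $s(x)=e_i\otimes x-\nabla_ix$. The linearity of $s$ is the first identity in \eqref{connection}. The agreement of these expressions on overlaps is the second.
\end{proof}

\subsection{Flatness of the Components}
The categorical definition of $\HH_{n-1}(Y)$ is the group $\Ext^1(\Delta_*\omega_Y^{-1},\Delta_*\shO_Y)$. We tensor with $\omega_Y$ on the source factor and use the Hochschild--Kostant--Rosenberg isomorphism, multiplied by $\sqrt{\mathrm{td}_Y}$. This gives an isomorphism
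\begin{equation}\label{HKR}
\HH_{n-1}(Y)\cong\Ext^1_{Y\times Y}(\Delta_*\shO_Y,\Delta_*\omega_Y),\qquad c\mapsto\eta(c).
\end{equation}
We use three of its properties.

\begin{enumerate}
\item[(H1)] $\partial_{\eta(c)}=0$ if and only if $c\in H^{n,1}(Y)$. Indeed, the HKR isomorphism is induced by the local isomorphism $\Delta^*\Delta_*\shO_Y\cong\bigoplus_p\Omega^p_Y[p]$. So it identifies the locally trivial classes with $H^1(Y,\Omega^n_Y)$, and multiplication by $\sqrt{\mathrm{td}_Y}$ preserves this subspace.
\item[(H2)] A Fourier--Mukai functor $\Phi$ with kernel $P$ induces a map $\Phi_*$ on categorical Hochschild homology. By its definition \cite[\S4]{CW}, the morphism of kernels $\Phi_*\eta$ factors through a convolution $P\circ P'$, where $P'$ is a twist and shift of an adjoint kernel. Hence $(\Phi_*\eta)_E$ factors through an object in the image of $\Phi$, for every $E$.
\item[(H3)] Under \eqref{HKR}, the map $\Phi_*$ corresponds to $\Phi^H$ \cite[Theorem 1.2]{MS}.
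\end{enumerate}

The rest of the proof of Theorem \ref{main} will use only the following condition on the SOD.

\begin{conditionF}
Both $\shA$ and $\shB$ are flat along the same nonzero derivation $\partial\colon\shO_Y\to\omega_Y$, possibly with different cocycles $\tau_{\shA}$ and $\tau_{\shB}$.
\end{conditionF}

\begin{proposition}\label{flat}
If $\shA$ is anisotropic in degree $n-1$, then Condition {\rm(F)} holds.
\end{proposition}

\begin{proof}
Take $a$ and $b$ as in Lemma \ref{twoclasses}. By (H1), the derivation $\partial:=\partial_{\eta(a)}$ is nonzero and equals $\partial_{\eta(b)}$.

Since $a=\pr_{\shA}^H(a)$, properties (H2) and (H3) show that $\eta(a)_E$ always factors through an object of $\shA$. So it vanishes for $E\in{}^\perp\shA=\shB$, and $\shB$ is flat along $\partial$ by Lemma \ref{splitting}.

In the same way, $\eta(b)_E=0$ for $E\in{}^\perp\shB$, so ${}^\perp\shB$ is flat along $\partial$. By Serre duality, $\shA=({}^\perp\shB)\otimes\omega_Y$. Hence $\shA$ is flat along $\partial$ by \eqref{twist}.
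\end{proof}

\section{Decomposition of Skyscraper Sheaves}\label{sec:local}

Assume Condition (F). Let $\sigma$ be the form that corresponds to $\partial$, and let $y\in Y$ be a closed point with $\sigma(y)\neq0$. A hat denotes the completed stalk at $y$.

A vector field that does not vanish at $y$ can be straightened formally. So $\widehat\shO$ has a regular system of parameters $x_1,\dots,x_{n-1},t$ with $\partial x_j=0$ for all $j$. Fix any such system, and put
\[
\fp=(x_1,\dots,x_{n-1}),\qquad N[\fp]=\{x\in N\mid\fp x=0\}
\]
for an $\widehat\shO$-module $N$. Thus $\fp$ is the ideal of the formal leaf through $y$.

The element $\partial t$ generates $\widehat\omega_Y$, and in this trivialization $\partial$ becomes $\partial/\partial t$. By a \emph{connection} on an $\widehat\shO$-module $N$ we mean a $\CC$-linear map $\nabla\colon N\to N$ with $\nabla(hx)=h\nabla x+(\partial h/\partial t)x$. A $(\partial,\tau)$-connection on a sheaf $F$ induces a connection on $\widehat F$ by continuity.

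\begin{lemma}\label{torsion}
Let $N$ be a finitely generated $\widehat\shO$-module with a connection. Then neither $N$ nor any of the modules $\Ext^j_{\widehat\shO}(\widehat\shO/\fp,N)$ has nonzero $t$-torsion.
\end{lemma}

\begin{proof}
Let $T\subset N$ be the submodule of elements killed by a power of $t$. It is preserved by $\nabla$, since $t^lx=0$ implies $t^{l+1}\nabla x=0$. Choose the least $l\geq0$ with $t^lT=0$. If $l>0$, then $0=\nabla(t^lx)=l\,t^{l-1}x$ for all $x\in T$, contrary to the choice of $l$. Hence $T=0$.

The modules $\Ext^j(\widehat\shO/\fp,N)$ are the cohomology of the Koszul complex of $x_1,\dots,x_{n-1}$ on $N$. Its differentials commute with $\nabla$. So these modules are finitely generated and carry connections, and the first part applies to them.
\end{proof}

\begin{lemma}\label{point}
There is an exact sequence
\begin{equation}\label{FG}
0\longrightarrow F\longrightarrow G\longrightarrow\shO_y\longrightarrow0
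\end{equation}
of coherent sheaves on $Y$ in which $F$ has a $(\partial,\tau_{\shA})$-connection and $G$ has a $(\partial,\tau_{\shB})$-connection. It induces an exact sequence
\begin{equation}\label{socle}
0\longrightarrow\widehat F[\fp]\longrightarrow\widehat G[\fp]\longrightarrow\CC\longrightarrow0.
\end{equation}
\end{lemma}

\begin{proof}
Take the triangle $B\to\shO_y\to A$ with $A\in\shA$ and $B\in\shB$. It gives an exact sequence
\[
0\longrightarrow\shH^{-1}(A)\longrightarrow\shH^0(B)\longrightarrow\shO_y\longrightarrow\shH^0(A).
\]
The last map vanishes, because the completed stalk of $\shH^0(A)$ has no $t$-torsion by Lemma \ref{torsion}. So we take $F=\shH^{-1}(A)$ and $G=\shH^0(B)$.

Now complete \eqref{FG} and apply $\Hom(\widehat\shO/\fp,-)$. The image of the connecting map $\CC\to\Ext^1(\widehat\shO/\fp,\widehat F)$ is killed by $t$, so it is zero by Lemma \ref{torsion}. This gives \eqref{socle}.
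\end{proof}

Note that the map $F\to G$ is not required to respect the connections.

\begin{lemma}\label{algebraic}
The point $y$ lies on an irreducible algebraic curve tangent to the foliation.
\end{lemma}

\begin{proof}
By \eqref{socle} and Lemma \ref{torsion}, $\widehat G[\fp]$ is a nonzero torsion-free module over $\widehat\shO/\fp=\CC[[t]]$. Hence $\fp$ is an associated prime of $\widehat G$.

Put $\fq=\fp\cap\shO_{Y,y}$. Since completion is flat, $\fp$ is an associated prime of $\widehat\shO/\fq\widehat\shO$ \cite[Theorem 23.2]{Mat}. This ring is the completion of a local ring of an algebraic variety, so it is reduced and equidimensional. It follows that $\dim\shO_{Y,y}/\fq=\dim\widehat\shO/\fp=1$.

Finally, $\partial\fp\subset\fp\,\widehat\omega_Y$ implies $\partial\fq\subset\fq\,\omega_{Y,y}$. So the curve defined by $\fq$ is tangent to the foliation.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

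By Proposition \ref{flat}, Condition (F) holds. We keep the notation $\partial$, $\sigma$, $\tau_{\shA}$ and $\tau_{\shB}$.

\subsection{The Family of Leaves}\mbox{}

\begin{description}
\item[Step 1]
By Lemma \ref{algebraic}, the leaf through a general point is algebraic. The closures of the general leaves then form a family in the Chow variety whose total space maps birationally to $Y$ \cite[Lemma 3.2]{AD}. After resolving singularities, we obtain smooth projective varieties $Y'$ and $S$ and morphisms
\[
Y\xleftarrow{\ \pi\ }Y'\xrightarrow{\ f\ }S.
\]
Here $\pi$ is birational, $\dim S=n-1$, and $f$ is surjective with connected fibers, the general one being tangent to the foliation.

\item[Step 2]
Let $U\subset S$ be a dense open subset over which $f$ is smooth. Tangency means that $f^*dh\wedge\pi^*\sigma=0$ for all local functions $h$ on $U$. So over $U$, the form $\pi^*\sigma$ is a section of the line subbundle $f^*\omega_U\subset\Omega^{n-1}_{Y'}$. As the fibers are proper and connected, $\pi^*\sigma=f^*s$ for some nonzero $s\in H^0(U,\omega_U)$.

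Let $E$ be a $\pi$-exceptional prime divisor. The pullback of $\sigma$ to the smooth locus of $E$ vanishes, since $\dim\pi(E)\leq n-2$. If $E$ dominated $S$, the pullback of $s$ to it would be nonzero. Hence $E$ does not dominate $S$.

The exceptional locus of $\pi$ is a union of divisors, because $Y$ is smooth. So we may shrink $U$ until $f^{-1}(U)$ misses this locus and $s$ has no zeros. Then $\pi$ identifies $f^{-1}(U)$ with an open subset $Y_U\subset Y$ on which $\sigma$ has no zeros, and $f\colon Y_U\to U$ is smooth and projective.
\end{description}

\subsection{Slopes on a Leaf}
Let $i\colon C\hookrightarrow Y$ be the fiber over a point $u\in U$, and let $g$ be its genus. Let $x_1,\dots,x_{n-1}$ be the pullbacks of local parameters at $u$. They generate the ideal $I_C$ near $C$ and satisfy $\partial x_j=0$. Since $\sigma$ has no zeros on $C$, there is an isomorphism $\omega_Y|_C\cong\Omega^1_C$ under which $\partial$ induces the differential $d\colon\shO_C\to\Omega^1_C$.

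\begin{description}
\item[Step 3]
A cocycle $\tau$ with values in $\omega_Y$ restricts to a class $\mu(\tau)\in H^1(C,\Omega^1_C)\cong\CC$. We normalize the last isomorphism so that the cocycle $g_{ij}^{-1}dg_{ij}$ of a line bundle on $C$ is sent to its degree. By \eqref{twist},
\begin{equation}\label{slopetwist}
\mu(\tau^L)=\mu(\tau)+\deg L|_C.
\end{equation}

Let $V$ be a coherent $\shO_C$-module with a $(\partial,\tau)$-connection. It is locally free by Lemma \ref{torsion}, say of rank $r$. The $\nabla_i$ induce ordinary local connections on $\det V$ that differ by $r\tau_{ij}|_C$. Comparing them with the local connections given by trivializations of $\det V$, we find
\begin{equation}\label{slope}
\deg V=\mu(\tau)\rank V.
\end{equation}

Now let $F$ be any coherent sheaf on $Y$ with a $(\partial,\tau)$-connection. The $\nabla_i$ commute with the differentials of the Koszul complex of $x_1,\dots,x_{n-1}$ on $F$. So its cohomology sheaves inherit $(\partial,\tau)$-connections and satisfy \eqref{slope}. These sheaves are the derived restrictions $L_ji^*F$. The one with $j=n-1$ is the subsheaf $F[I_C]\subset F$ of sections killed by $I_C$.

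\item[Step 4]
Put $\mu_{\shA}=\mu(\tau_{\shA})$ and $\mu_{\shB}=\mu(\tau_{\shB})$. Choose $y\in C$ and apply Lemma \ref{point} with the functions $x_j$ above, so that $\fp=I_C\widehat\shO$. The sequence
\[
0\longrightarrow F[I_C]\longrightarrow G[I_C]\longrightarrow\shO_y\longrightarrow0
\]
is exact away from $y$ by \eqref{FG}, and at $y$ by \eqref{socle}. By Step 3, its first two terms are vector bundles on $C$. They have the same rank $r\geq1$, and their degrees differ by one. Therefore \eqref{slope} gives
\begin{equation}\label{first}
\mu_{\shB}-\mu_{\shA}=\frac1r.
\end{equation}
\end{description}

\subsection{Comparison with the Mutated SOD}\mbox{}

\begin{description}
\item[Step 5]
Mutating $\shB$ to the left through $\shA$ gives, by \cite{BK},
\begin{equation}\label{mutated}
D(Y)=\langle\shB\otimes\omega_Y,\shA\rangle.
\end{equation}
This SOD satisfies Condition (F) with the same $\partial$, so it has the same leaves. By \eqref{slopetwist}, the slope of its first component is $\mu_{\shB}+2g-2$. Step 4 applied to \eqref{mutated} yields an integer $r'\geq1$ with
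\begin{equation}\label{second}
\mu_{\shA}-(\mu_{\shB}+2g-2)=\frac1{r'}.
\end{equation}
The sum of \eqref{first} and \eqref{second} is
\[
2-2g=\frac1r+\frac1{r'}.
\]
Hence $g=0$ and $r=r'=1$. In particular $k:=\mu_{\shA}=\deg F[I_C]$ is an integer, and $\mu_{\shB}=k+1$.

\item[Step 6]
A direct summand of a sheaf with a $(\partial,\tau)$-connection inherits one, by composing $\nabla_i$ with the projection. So by \eqref{slope}, a bundle on $C\cong\PP^1$ with such a connection is a sum of line bundles of degree $\mu(\tau)$. Step 3 now shows that
\[
i^*\shA\subset\langle\shO_C(k)\rangle,\qquad i^*\shB\subset\langle\shO_C(k+1)\rangle.
\]
The first inclusion is (2). By the second, for all $B\in\shB$ we have
\[
\Ext^\bullet_Y(B,\shO_C(k))=\Ext^\bullet_C(i^*B,\shO_C(k))=0.
\]
Thus $\shO_C(k)\in\shB^\perp=\shA$. The same argument for \eqref{mutated} gives $\shO_C(k-1)\in\shB\otimes\omega_Y$, that is, $\shO_C(k+1)\in\shB$. This proves (1).

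It follows that $\pr_{\shB}(\shO_y)=\shO_C(k+1)$ for $y\in C$. Since $\pr_{\shB}$ is a Fourier--Mukai functor, the Euler characteristic of this object does not depend on $y$. Hence $k$ does not depend on $C$.

\item[Step 7]
Let $R\colon D(Y)\to\shA$ be the right adjoint of the inclusion. Then $\Se_{\shA}=R\circ\Se_Y$ on $\shA$, and $R$ kills $\shA^\perp=\shB\otimes\omega_Y$. Applying $R$ to the sequence
\[
0\longrightarrow\shO_C(k-2)\longrightarrow\shO_C(k-1)^{\oplus2}\longrightarrow\shO_C(k)\longrightarrow0
\]
gives $R(\shO_C(k-2))\cong\shO_C(k)[-1]$. Therefore
\[
\Se_{\shA}(\shO_C(k))\cong R(\shO_C(k-2))[n]\cong\shO_C(k)[n-1].
\]
This is (3), and Theorem \ref{main} is proved.\qed
\end{description}

\section{Proofs of Theorems \ref{K3} and \ref{other}}\label{sec:app}

An admissible subcategory of $D(Z)$ embeds into $D(Z\times\PP^j)$ by pullback. So a category of geometric dimension at most $n$ embeds into the derived category of a variety of dimension exactly $n$.

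\subsection{Proof of Theorem \ref{K3}}
Put $\shA=\Ku(W)$. It is a connected Calabi--Yau category of dimension two (\cite{Kuz19}, \cite{KP}), and $\HH_2(\shA)=H^{3,1}(W)$ is a line. So $\shA$ is anisotropic in degree two.

\smallskip
(a)$\Rightarrow$(b). Apply Theorem \ref{main} with $n=3$, and let $v$ be the class of $\shO_C(k)\in\shA$. Distinct fibers are disjoint and give the same numerical class, so $\chi(v,v)=0$. For a line bundle $L$ on $Y$, put $w_L=[\pr_{\shA}\shO_Y]-[\pr_{\shA}L]$. Since $\pr_{\shA}$ is left adjoint to the inclusion,
\begin{equation}\label{degree}
\chi(w_L,v)=\chi(\shO_Y,\shO_C(k))-\chi(L,\shO_C(k))=\deg L|_C.
\end{equation}
For $L=\omega_Y^{-1}$ this number is $2$.

\smallskip
(b)$\Rightarrow$(c). We prove a slightly more precise statement:
\begin{itemize}
\item[$(*)$] If $\chi(v,v)=0$ and $\chi(w,v)=e>0$, then $\shA\cong D(M,\alpha)$ for a K3 surface $M$ and a Brauer class with $\alpha^e=1$.
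\end{itemize}
Dividing $v$ by a positive integer replaces $e$ by one of its divisors, so we may assume that $v$ is primitive. By \cite[Theorem 1.6]{BLMNPS} for cubics and \cite[Theorem 1.5]{PPZ} for Gushel--Mukai fourfolds, $\shA$ has a stability condition for which the moduli space $M$ of stable objects of class $v$ is a smooth projective K3 surface. A twisted universal family $\shE$ on $M\times W$ defines a functor $D(M,\alpha)\to\shA$ for some $\alpha\in\Br(M)$.

For $E,E'\in M$, stability and Serre duality show that $\Ext^j(E,E')=0$ for $j\notin[0,2]$, and that $\Hom(E,E)=\CC$. If $E\not\cong E'$, they also give $\Hom(E,E')=\Ext^2(E,E')=0$, and then $\Ext^1(E,E')=0$ because $\chi(v,v)=0$. By the twisted Bondal--Orlov criterion \cite[Theorem 3.2.1]{Cal00}, the functor is fully faithful. It is an equivalence, since a connected Calabi--Yau category has no nontrivial SOD \cite[\S5]{Kuz19}.

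Represent $w$ by an object $T\in\shA$. The relative derived $\Hom$ from $T$ to $\shE$ is a twisted perfect complex of rank $e$ on $M$. Its determinant is an $\alpha^{\pm e}$-twisted line bundle, so $\alpha^e=1$.

\smallskip
(c)$\Rightarrow$(a). If $\alpha=1$, take $Y=M\times\PP^1$. Otherwise, by de Jong's theorem that period equals index for surfaces \cite{dJ}, $\alpha$ is represented by a quaternion algebra over $\CC(M)$. A maximal order in it is an Azumaya algebra, because $\alpha$ is unramified and $M$ is a smooth surface. Its Severi--Brauer variety $Y$ is a smooth projective threefold, and $D(M,\alpha)$ is a component of $D(Y)$ by \cite{Ber}.

\smallskip
It remains to justify Table \ref{table}. We have $2\leq\gdim\shA\leq4$, and we have just decided when $\gdim\shA\leq3$. Suppose that $\shA\subset D(Z)$ for a surface $Z$. Then $H^{2,0}(Z)\neq0$, so $Z$ is not uniruled. Apply Theorem \ref{main} to $Y=Z\times\PP^1$. The curves $C$ are rational and cover an open subset of $Y$, so a general one has the form $\{z\}\times\PP^1$. In \eqref{degree} we may then take $\deg L|_C=1$, and $(*)$ gives $\shA\cong D(M)$. The converse is clear.

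Finally, for very general $W$, the lattice $(\Knum(\shA),-\chi)$ is $A_2$ in the cubic case \cite{AT} and $A_1^{\oplus2}$ in the Gushel--Mukai case \cite[\S2]{KP}. Both lattices are definite, so (b) fails.\qed

\subsection{Proof of Theorem \ref{other}(1)}
By Griffiths' residue theorem, $H^{N-1,1}(W)$ is the part of degree $2d-N-2$ of the Jacobian ring of $W$, which is nonzero. So $\Ku(W)$ is anisotropic in degree $N-2$ by Example \ref{examples}(3).

Suppose that $\gdim\Ku(W)\leq N-1$. Then Theorem \ref{main}(3), with $n=N-1$, gives a nonzero object $P\in\Ku(W)$ with $\Se(P)\cong P[N-2]$. On the other hand, $\Se^d\cong[(N+2)(d-2)]$ on $\Ku(W)$ \cite[\S4]{Kuz19}. Since $P$ is a bounded complex, we get $d(N-2)=(N+2)(d-2)$. This means $2d=N+2$, contrary to the assumption.\qed

\subsection{Proof of Theorem \ref{other}(2)}
Put $n=\dim Y$, and let $\Phi\colon D(X)\to D(Y)$ be the embedding, with kernel $\shE$. By Example \ref{examples}(2), Theorem \ref{main} applies to the image of $\Phi$. This proves the first assertion. For $u\in U$, let $C_u$ be the fiber over $u$, and write $\shO_{C_u}(k)=\Phi(Q_u)$. By Theorem \ref{main}(3), $Q_u\otimes\omega_X\cong Q_u$.

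We claim that some irreducible component of $\Supp\shE$ dominates both $X$ and $Y$. Take a nonzero $s\in H^{n-1,0}(X)$. By anisotropy, $\Phi^H(s)\notin H^{n,1}(Y)$, so its $(n-1,0)$-component is nonzero. This component is $\Gamma_*s$, where $\Gamma$ is the codimension $n-1$ part of the Mukai vector of $\shE$. We can represent $\Gamma$ by a $\QQ$-cycle supported on $\Supp\shE$. A component of $\Gamma$ that does not dominate $X$ kills $s$. A component that does not dominate $Y$ sends $s$ to a class of type $(n-1,0)$ supported on a proper closed subset, and such a class is zero. This proves the claim.

So for general $x\in X$, the object $\Phi(\shO_x)$ has nonzero restriction to some fiber $C_u$. By Theorem \ref{main}(2),
\[
\Ext^\bullet_X(\shO_x,Q_u)=\Ext^\bullet_Y(\Phi(\shO_x),\shO_{C_u}(k))\neq0,
\]
and hence $x\in\Supp Q_u$.

Now assume that $X$ is of general type. Each cohomology sheaf $\shH$ of $Q_u$ satisfies $\shH\otimes\omega_X\cong\shH$. Pulling back to the normalization of a curve in $\Supp\shH$ and comparing degrees, we see that $K_X$ has degree zero on that curve. As $K_X$ is big, no such curve passes through a general point. Hence $x$ is an isolated point of $\Supp Q_u$.

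Since $\Hom(Q_u,Q_u)=\CC$, the support is connected, so it equals $\{x\}$. Since also $\Ext^{<0}(Q_u,Q_u)=0$, the object $Q_u$ is a shift of $\shO_x$ \cite[Lemma 4.5]{Huy}. Thus $\Phi(\shO_x)$ is a shift of $\shO_{C_u}(k)$, and the fiber of $\Supp\shE$ over $x$ is exactly $C_u$.

The assignment $x\mapsto u$ is therefore a rational map $X\dashrightarrow U$. It is generically injective, because $x$ is recovered as the support of $Q_u$. As $\dim X=\dim U$, it is birational.\qed

\end{document}
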